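# Lorentz Space Estimates and Mean-Field Vortex Dynamics for the Three-Dimensional Ginzburg-Landau Equations with Applied Magnetic Field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the time-dependent Ginzburg-Landau equations in a periodic three-dimensional sample, when the applied field and the number of vortex lines are of order $|\log\varepsilon|$. We prove that well-prepared solutions converge to a vortex density model of Chapman's type, in which the lines move by curvature and by the Lorentz force. The currents converge strongly in $L^{2,\infty}$. Such a limit was known only in the plane and for vortices of one sign. We also show that the planar law proposed by Chapman, Rubinstein, Schatzman and E fails in general when the vorticity changes sign, even for smooth limiting data and well-prepared solutions.

## 1. Introduction

This paper concerns the motion of many vortex lines in a type-II superconductor. The material is described by a complex order parameter $u$ and a vector potential $A$, with energy

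$$G_\varepsilon(u,A)=\int_{\mathbb T^3} e_\varepsilon+\tfrac12|\operatorname{curl}A-h_{ex}|^2,\qquad e_\varepsilon=\tfrac12|\nabla_Au|^2+\frac{(1-|u|^2)^2}{4\varepsilon^2}.\tag{1.1}$$

Here $\mathbb T^3=\mathbb R^3/\mathbb Z^3$ and $\nabla_A=\nabla-iA$. Periodicity is understood up to gauge, so $u$ is a section of a Hermitian line bundle, which may depend on $\varepsilon$. We write

$$L=|\log\varepsilon|,\qquad h_{ex}=LH,$$

where $H$ is a fixed smooth vector field. This is the order of the first critical field. With $(\cdot,\cdot)$ the real scalar product on $\mathbb C$, the current, induced field and vorticity are

$$j_\varepsilon=(iu,\nabla_Au),\qquad h_\varepsilon=\operatorname{curl}A,\qquad \mu_\varepsilon=\operatorname{curl}j_\varepsilon+h_\varepsilon .$$

### 1.1 Results of [ST] and [T]

Serfaty and Tice [ST] showed that in the plane the energy left over after subtracting the cost of the vortices controls $\nabla_Au$ in the Lorentz space $L^{2,\infty}$. We measure this space by

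$$\|f\|_{2,\infty}^2=\sup_{\lambda>0}\lambda^2|\{|f|>\lambda\}|.$$

Tice [T] treated applied fields by completing squares in the lower bounds. For near-minimizers with many vortices he obtained weak-$*$ convergence of the normalized currents in $L^{2,\infty}$. He also obtained weak-$*$ convergence of the vorticities in the dual $\mathcal X^*$ of the space of functions with gradient in $L^{2,1}$.

These results help justify replacing the vortices of an equilibrium by a density. In bounded three-dimensional domains, Baldo, Jerrard, Orlandi and Soner [BJOS] identified the corresponding $\Gamma$-limit of $L^{-2}G_\varepsilon$. In our setting it reads

$$\mathcal G(v,h)=\frac12\int_{\mathbb T^3}|v|^2+|h-H|^2+|\omega|,\qquad \omega=\operatorname{curl}v+h,\tag{1.2}$$

where $v,h,\omega$ stand for the limits of $j_\varepsilon/L$, $h_\varepsilon/L$, $\mu_\varepsilon/L$. We ask whether the description by a density remains valid when the vortices move.

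### 1.2 The time-dependent equations

Let $\sigma>0$ be fixed, let $\Phi$ be the electric potential, and put $D_t=\partial_t-i\Phi$ and $E_\varepsilon=\nabla\Phi-\partial_tA$. The Gor'kov-Eliashberg equations are

$$D_tu=\nabla_A^2u+\varepsilon^{-2}(1-|u|^2)u,\qquad \sigma E_\varepsilon=\operatorname{curl}(h_\varepsilon-h_{ex})-j_\varepsilon .\tag{1.3}$$

By a solution we mean a smooth solution with $|u|\le1$. Smooth data with $|u|\le 1$ have a global solution, unique up to gauge. This is classical (see [Du] for bounded domains): in the gauge $\sigma\Phi=\operatorname{div}(A-A|_{t=0})$ the system is semilinear parabolic, and the maximum principle and the energy bound start the bootstrap.

The expected limit is

$$\begin{gathered}\partial_tv=\nabla\operatorname{div}v+E+V\times\omega,\qquad \partial_th=-\operatorname{curl}E,\\ \sigma E=\operatorname{curl}(h-H)-v,\qquad \omega=\operatorname{curl}v+h,\qquad\operatorname{div}h=0,\end{gathered}\tag{1.4}$$

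where the velocity of the vortex lines is

$$V=(\tau\cdot\nabla)\tau+2v\times\tau,\qquad\tau=\omega/|\omega|.\tag{1.5}$$

Thus $\partial_t\omega=\operatorname{curl}(V\times\omega)$. With $\sigma=0$ and without the curvature term, this is the model derived formally by Chapman [C]. Richardson and Stoth [RS] argued that Chapman's model is ill-posed unless it is regularized.

We call fields *planar* if they do not depend on $x_3$, if $v$ and $A$ are horizontal, and if $h$ and $H$ are vertical. For planar fields we identify $\omega$ with its third component, and (1.4)–(1.5) give

$$\partial_t\omega+\operatorname{div}\big(2|\omega|\,v\times\mathbf e_3\big)=0.\tag{1.6}$$

This is the law proposed for vorticities of either sign by Chapman, Rubinstein and Schatzman [CRS] and by E [E]. See [AMS] for its analysis.

### 1.3 The result of [Se]

The motion of finitely many planar vortices is well understood, also with applied fields and currents; see [T2] and its references. After work of Kurzke and Spirn [KS] on very dilute configurations, Serfaty [Se] proved the planar mean-field limit for $1\ll N\le CL$ vortices. She assumes well-prepared data and a regular limit with $\omega\ge0$. Her Appendix C adapts the computation to (1.3), and for $N\sim L$ it gives the planar form of (1.4)–(1.5). Duerinckx and Serfaty [DS] added pinning and forcing. The case of vorticity without a sign is stated as an open problem in [Se].

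In three dimensions, vortex lines of bounded total length move by mean curvature for the equation without gauge [AS, BOS]. We know of no derivation of a dissipative density model for a diverging number of lines.

### 1.4 Main result

We use a notion of classical solution that allows $\omega$ to vanish. A smooth solution $(v,h,V)$ of (1.4) on $\mathbb T^3\times[0,T]$ is *calibrated* if there are a smooth vector field $X$ and a constant $K$ such that $|X|\le1$, $X\cdot\omega=|\omega|$, and, for every unit vector $\tau$,

$$|V-(2v+\operatorname{curl}X)\times\tau|^2\le K(1-X\cdot\tau),\tag{1.7}$$

$$\tau\cdot\big((\tau\cdot\nabla)V+V\times\operatorname{curl}X-\partial_tX\big)\le K(1-X\cdot\tau).\tag{1.8}$$

Taking $\tau=X$ in (1.7) shows that (1.5) holds wherever $\omega\ne0$.

Smooth initial data with $|u|\le1$ are *well prepared* for $(v_0,h_0)$ if

$$j_\varepsilon/L\rightharpoonup v_0,\quad h_\varepsilon/L\rightharpoonup h_0\ \text{ in }L^2,\qquad\limsup_{\varepsilon\to0}L^{-2}G_\varepsilon\le\mathcal G(v_0,h_0).\tag{1.9}$$

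No assumption is made on the shape or the separation of the individual lines.

**Theorem 1 (Mean-field limit).** *Let $(v,h,V)$ be a calibrated solution on $[0,T]$. Consider solutions of (1.3) whose data are well prepared for $(v(0),h(0))$. Then for every $t\in[0,T]$ we have $L^{-2}G_\varepsilon(t)\to\mathcal G(v(t),h(t))$ and*

$$\Big\|\frac{\nabla_{A}u}{L}-iuv\Big\|_{2,\infty}+\Big\|\frac{j_\varepsilon}{L}-v\Big\|_{2,\infty}+\Big\|\frac{h_\varepsilon}{L}-h\Big\|_{L^2}\to0 .\tag{1.10}$$

By duality, $\mu_\varepsilon(t)/L\to\omega(t)$ strongly in $\mathcal X^*$. The space $L^{2,\infty}$ cannot be replaced by $L^2$ unless $\omega=0$. The next theorem shows that the hypotheses are met by a large class of data.

**Theorem 2 (Solutions and data).** *Let $v_0,h_0$ be smooth with $\operatorname{div}h_0=0$, and set $\omega_0=\operatorname{curl}v_0+h_0$.*

1. *Every smooth solution of (1.4)–(1.5) whose vorticity vanishes nowhere is calibrated.*
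2. *If $\omega_0=\rho_0X_0$ with $\rho_0\ge0$ and $X_0$ a smooth unit vector field, then there is a calibrated solution with data $(v_0,h_0)$ on some interval $[0,T]$, $T>0$.*
3. *The same holds for planar data if the positive and negative parts of $\omega_0$ have disjoint supports.*
4. *Well-prepared data for $(v_0,h_0)$ always exist. They can be taken planar if $(v_0,h_0)$ is.*

### 1.5 Arbitrary data

The main difficulty is the stress tensor

$$\mathcal T_\varepsilon=(\nabla_Au\otimes\nabla_Au)-e_\varepsilon I,$$

where the first term has entries $(D_ku,D_lu)$ and $D_k=\partial_k-iA_k$. The vortex cores contribute to it at leading order. A Gronwall argument needs this contribution up to an error that is *linear* in the energy excess. The product estimate of [SS] gives only the square root of the excess.

We prove the linear bound for all data and all times. Write $S(v)=v\otimes v-\frac12|v|^2I$.

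**Theorem 3 (Limiting stress).** *Consider solutions of (1.3) with $G_\varepsilon(0)\le C_0L^2$, and let $T>0$. Along a subsequence, $j_\varepsilon(t)/L\rightharpoonup v_*(t)$ and $h_\varepsilon(t)/L\rightharpoonup h_*(t)$ in $L^2$ for every $t\in[0,T]$. The vorticity $\omega_*=\operatorname{curl}v_*+h_*$ is a measure, which we write as $\rho_*\tau$ with $\rho_*=|\omega_*|$. As measures on $\mathbb T^3\times(0,T)$,*

$$L^{-2}e_\varepsilon\overset*\rightharpoonup\tfrac12|v_*|^2+\tfrac12\rho_*+\mathfrak e,\qquad \mathfrak e\ge0,\tag{1.11}$$

$$L^{-2}\mathcal T_\varepsilon\overset*\rightharpoonup S(v_*)-\tfrac12\rho_*\,\tau\otimes\tau+\mathcal R,\qquad|\mathcal R|\le C\mathfrak e,\tag{1.12}$$

*with $C$ universal. If $\mathfrak e=0$, there is $V_*\in L^2(\rho_*)$ such that $(v_*,h_*,V_*)$ solves (1.4) in distributions, together with the following weak form of (1.5):*

$$\rho_*V_*=\operatorname{div}(\rho_*\tau\otimes\tau)-2\operatorname{div}S(v_*)+2v_*\operatorname{div}v_*+2v_*\times h_* .\tag{1.13}$$

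### 1.6 Vortices of both signs

The law (1.6) presumes that vortices of opposite signs cancel as soon as their densities meet. The equations (1.3) do not force this. For $N\sim L$, the following result answers negatively the question whether the sign condition of [Se] can simply be dropped.

**Theorem 4 (Failure of the signed law).** *Let $H=0$. There are a smooth planar field $v_0$, a time $T>0$, and a sequence of planar solutions of (1.3) with $\varepsilon\to0$, well prepared for $(v_0,0)$, with the following properties.*

1. *We have $j_\varepsilon/L\rightharpoonup v$ and $h_\varepsilon/L\rightharpoonup h$ in $L^2(\mathbb T^3\times(0,T))$, with $v$ continuous and $\omega=\operatorname{curl}v+h$ bounded.*
2. *We have $\omega=\rho^+-\rho^-$, where $\rho^\pm\ge0$ solve $\partial_t\rho^\pm\pm\operatorname{div}(2\rho^\pm v\times\mathbf e_3)=0$. The product $\rho^+\rho^-$ vanishes identically at $t=0$, but not for small $t>0$.*
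3. *Equation (1.6) fails on every interval $(0,t)$.*

The two-species system in item 2 is analogous to the Groma-Balogh model for dislocations. A different obstruction for signed particle systems, caused by dipoles, appears in [GMPS]. For particles on a line, convergence to the signed law does hold [MPP].

We do not treat boundaries or the regime $N\gg L$. We also make no claim about the behavior of typical signed data.

### 1.7 Plan

Section 2 proves the lower bounds. They use the integrality of circulations in place of vortex balls. The decomposition into discs is that of Fefferman and de la Llave [FL]. Averaging it over ellipses yields (1.12).

Section 3 proves Theorem 3, and Section 4 proves Theorem 1. There we combine the modulated energy of [Se] with a calibration, in the manner of Jerrard and Smets [JS] and Fischer, Laux and Simon [FLS]. Section 5 proves Theorem 2, and Section 6 proves Theorem 4.

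## 2. Circulations and lower bounds

### 2.1 Definitions and notation

No equation is used in this section. Let $\mathcal U$ be $\mathbb T^3$, or $\mathbb T^3$ times a bounded open interval, and let $n=\dim\mathcal U$. In the first case $\mathsf A=A$. In the second, time is the coordinate $x_0$ and $\mathsf A=(\Phi,A)$. We set $D=\nabla-i\mathsf A$ and $\mathsf j=(iu,Du)$, and we usually omit the subscript $\varepsilon$. We consider sequences of smooth configurations satisfying the following.

**(H1)** $|u|\le1$ and $\int_{\mathcal U}|Du|^2+|d\mathsf A|^2+\varepsilon^{-2}(1-|u|^2)^2\le CL^2$.

**(H2)** $\mathsf j/L\rightharpoonup\mathsf v$ and $d\mathsf A/L\rightharpoonup\mathsf F$ in $L^2$, and $L^{-2}(D_\alpha u,D_\beta u)\overset*\rightharpoonup\mathsf v_\alpha\mathsf v_\beta+M_{\alpha\beta}$.

Given (H1), we can achieve (H2) by extraction. Put $k=\mathsf j/L-\mathsf v$. Since $|\mathsf j\cdot a|\le|a\cdot Du|$ for every vector $a$, we have

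$$\limsup\int\chi^2B(k,k)\le\int\chi^2B:dM\tag{2.1}$$

for every test function $\chi$ and every constant matrix $B\ge0$. In particular $M\ge0$. We write $M'$ for the spatial $3\times3$ block of $M$.

The limiting Jacobian is the two-form $\mathcal J=d\mathsf v+\mathsf F$. For spatial vectors, $\mathcal J(a,b)=\omega\cdot(a\times b)$, where $\omega$ is the limit of $\mu_\varepsilon/L$.

Relations between measures are read on their densities with respect to a common dominating measure. An inequality proved for all constant vectors can then be used with variable ones.

### 2.2 The basic lower bound

For $a,b,\xi\in\mathbb R^n$ put $|\xi|_{ab}^2=(a\cdot\xi)^2+(b\cdot\xi)^2$. The Fourier transform is unitary. The fields $g$ below are needed only for the Lorentz estimate.

**Lemma 2.1.** *Assume (H1)–(H2). Let $\chi$ be smooth and supported in a small ball of $\mathcal U$. Let $g=g_\varepsilon$ be vector fields with $\|g\|_{L^\infty}\|g\|_{L^1}\le CL^2$, and set $f=\chi\,(k-g/L)$. Then for all $a,b\in\mathbb R^n$,*

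$$\liminf\int_{|\xi|_{ab}>L}\frac{|(a\cdot\xi)(b\cdot\hat f)-(b\cdot\xi)(a\cdot\hat f)|^2}{|\xi|_{ab}^2}\,d\xi\ \ge\ |\langle\mathcal J(a,b),\chi^2\rangle| .\tag{2.2}$$

*Proof.* We work in a trivialization near $\operatorname{supp}\chi$, and we may assume $a,b$ independent. Consider the loop $\gamma(\theta)=x+r(a\cos\theta+b\sin\theta)$, with $\varepsilon L^2\le r\le L^{-2}$. For a vector field $Z$ let $c_Z(x,r)=\frac1{2\pi}\oint_\gamma Z$. Put

$$m=c_{\mathsf j+\mathsf A},\qquad\delta=\operatorname{dist}(m,\mathbb Z).$$

*Step 1: $m$ is almost an integer.* Let $e$ be the integrand in (H1). We claim that $\delta\le C\varepsilon r\int_0^{2\pi}e(\gamma)\,d\theta$.

If $|u|\ge\frac12$ on $\gamma$, write $u=|u|e^{i\varphi}$ there. The claim follows from

$$|\mathsf j+\mathsf A-\nabla\varphi|\le2(1-|u|^2)|Du|\le\varepsilon e.$$

Otherwise it suffices to bound $\varepsilon r\int e(\gamma)\,d\theta$ below by a constant. If $|u|\le\frac34$ on $\gamma$, the potential term does this, because $r\ge\varepsilon$. If not, $|u|$ crosses $[\frac12,\frac34]$, and

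$$c\le\int(1-|u|^2)\big|\partial_\theta|u|\big|\,d\theta\le C\varepsilon r\int e(\gamma)\,d\theta .$$

This proves the claim. Integrating in $x$ gives

$$\int\chi^2\delta\,dx\le C\varepsilon rL^2\le Cr^2.\tag{2.3}$$

*Step 2: the mean of $m$.* By Stokes' theorem, $m$ is $r^2/2$ times the average of $d(\mathsf j+\mathsf A)(a,b)$ over the disc bounded by $\gamma$. Also $d(\mathsf j+\mathsf A)/L\rightharpoonup\mathcal J$ in $H^{-1}_{loc}$. Hence, uniformly in $r$,

$$\int\chi^2m\,dx=\frac{r^2L}{2}\big(\langle\mathcal J(a,b),\chi^2\rangle+o(1)\big).\tag{2.4}$$

*Step 3: from $m$ to its square.* Every real $s$ satisfies $s^2\ge|s|-\operatorname{dist}(s,\mathbb Z)$. We use this in two ranges of radii.

- If $r\|g\|_{L^\infty}\le1/L$, then $|c_g|\le C/L$, and $(m-c_g)^2\ge(1-C/L)|m|-\delta$.
- If $r\ge\|g\|_{L^1}$, then $\int\chi^2|c_g|\le Cr^2$, and $(m-c_g)^2\ge|m|-2|c_g|-\delta$.

The remaining radii have $dr/r$-measure at most $\log(CL^3)$, while $[\varepsilon L^2,L^{-2}]$ has measure $L-4\log L$. So (2.3) and (2.4) give

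$$\int_{\varepsilon L^2}^{L^{-2}}\!\!\int\chi^2(m-c_g)^2\,dx\,\frac{dr}{r^3}\ge\frac{L^2}{2}\big(|\langle\mathcal J(a,b),\chi^2\rangle|-o(1)\big).\tag{2.5}$$

*Step 4: Plancherel's theorem.* Let $f_1=\chi(\mathsf j-g)/L$. It is bounded in $L^2$, since $\|g\|_{L^2}\le CL$. The function $\chi$ varies by $O(r)$ on $\gamma$, and Stokes' theorem gives $\|\chi c_{\mathsf A}\|_{L^2}\le Cr^2L$. Therefore

$$\|\chi(m-c_g)-Lc_{f_1}\|_{L^2(dx)}\le Cr^2L.$$

This error is negligible in (2.5). With $J_1$ the Bessel function,

$$\hat c_{f_1}(\xi,r)=irJ_1(r|\xi|_{ab})\,\frac{(a\cdot\xi)(b\cdot\hat f_1)-(b\cdot\xi)(a\cdot\hat f_1)}{|\xi|_{ab}},\qquad\int_0^\infty J_1(s)^2\frac{ds}s=\frac12 .$$

Since $|J_1(s)|\le s$, the frequencies $|\xi|_{ab}\le L$ contribute $O(L^{-2})$ to $\int_0^{L^{-2}}\|c_{f_1}\|_{L^2}^2r^{-3}dr$. Thus (2.5) gives (2.2) for $f_1$. Finally $f_1-f=\chi\mathsf v$ is a fixed $L^2$ function, so its contribution on $\{|\xi|_{ab}>L\}$ tends to zero. ∎

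### 2.3 Product and Lorentz space estimates

The first consequence is a form of the product estimate of Sandier and Serfaty [SS].

**Proposition 2.2.** *Under (H1)–(H2), $\mathcal J$ is a measure, and*

$$|\mathcal J(a,b)|\le M(a,a)+M(b,b)\qquad\text{for all }a,b.\tag{2.6}$$

*In particular $|\omega|\le\operatorname{tr}M'$.*

*Proof.* The integrand in (2.2) is at most $|a\cdot\hat f|^2+|b\cdot\hat f|^2$. Take $g=0$ and use (2.1). The distributions $M(a,a)+M(b,b)\pm\mathcal J(a,b)$ are then nonnegative on squares of test functions with small support. Every nonnegative test function with small support is a limit of such squares, so these distributions are nonnegative measures. For the last claim take $a,b$ orthonormal and orthogonal to $\omega$. ∎

The second consequence is a three-dimensional counterpart of the estimates of [ST, T].

**Proposition 2.3.** *Let $\mathcal U=\mathbb T^3$. Suppose $|u|\le1$, $G_\varepsilon\le CL^2$, $j_\varepsilon/L\rightharpoonup v$ and $h_\varepsilon/L\rightharpoonup h$. Then*

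$$\frac{2G_\varepsilon}{L^2}\ge2\mathcal G(v,h)+\Big\|\frac{j_\varepsilon}L-v\Big\|_{2,\infty}^2+\Big\|\frac{\nabla_Au-iuj_\varepsilon}L\Big\|_{L^2}^2+\Big\|\frac{h_\varepsilon}L-h\Big\|_{L^2}^2-o(1).\tag{2.7}$$

*Proof.* We may argue along subsequences. Since $|u|\le1$,

$$|\nabla_Au|^2\ge|\nabla_Au-iuj_\varepsilon|^2+|j_\varepsilon|^2.$$

Expanding the squares about the weak limits, we are left to prove that

$$\|k\|_{L^2}^2\ge\|k\|_{2,\infty}^2+\int|\omega|-o(1).$$

Choose $\lambda=\lambda_\varepsilon$ so that the set $\Omega_\lambda=\{|k|>\lambda\}$ satisfies $\lambda^2|\Omega_\lambda|\ge\|k\|_{2,\infty}^2-\varepsilon$. Let $g=L\lambda\,\mathbf 1_{\Omega_\lambda}k/|k|$. Then $\|g\|_{L^\infty}\|g\|_{L^1}\le L^2\|k\|_{L^2}^2$, and $\tilde k=k-g/L$ satisfies

$$|\tilde k|^2\le|k|^2-\lambda^2\mathbf 1_{\Omega_\lambda}.$$

Let $\tilde M$ be a weak-$*$ limit of $\tilde k\otimes\tilde k$. By Lemma 2.1 and the previous proof, $|\omega|\le\operatorname{tr}\tilde M$. Integrating gives the claim. ∎

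### 2.4 The stress of the vortex cores

We now average (2.2) over all rotations of one ellipse. Let $\langle\cdot\rangle$ be the Haar average over oriented orthonormal frames $R=(n_1,n_2,n_3)$ of $\mathbb R^3$. For a traceless symmetric matrix $\Sigma$, set

$$Q_R(\xi,\eta)=\frac{|n_3\cdot(\xi\times\eta)|^2}{\frac13(n_1\cdot\xi)^2+3(n_2\cdot\xi)^2},\qquad\Theta_R=2\Sigma(n_1,n_1)+6\Sigma(n_2,n_2).$$

**Lemma 2.4.** *For real vectors $\xi\ne0$ and $\eta\perp\xi$, and for a unit vector $\tau$,*

$$\langle Q_R\rangle=\tfrac12|\eta|^2,\quad\langle\Theta_RQ_R\rangle=\Sigma(\eta,\eta),\quad\langle|n_3\cdot\tau|\rangle=\tfrac12,\quad\langle\Theta_R|n_3\cdot\tau|\rangle=-\tfrac12\Sigma(\tau,\tau).$$

*Proof.* Take $|\xi|=|\eta|=1$. In the orthonormal basis $(\xi\times\eta,\eta,\xi)$ write

$$n_3=(\sin\vartheta\cos\psi,\sin\vartheta\sin\psi,\cos\vartheta).$$

The projection of $\xi$ on $n_3^\perp$ is $p\sin\vartheta$ for a unit vector $p$. The vector $p'=(-\sin\psi,\cos\psi,0)$ completes $p$ to a basis of $n_3^\perp$. If $n_1=p\cos\theta+p'\sin\theta$, then

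$$Q_R=\cos^2\psi\;P(\theta),\qquad P(\theta)=\frac3{5-4\cos2\theta}.$$

The Poisson kernel $P$ is even and has mean $1$, and $P\cos2\theta$ has mean $\frac12$. This gives the first identity. It also shows that the mean of $P\Theta_R$ in $\theta$ is

$$3\Sigma(p,p)+5\Sigma(p',p')=2\Sigma(p',p')-3\Sigma(n_3,n_3).$$

Next,

$$\langle\cos^2\psi\;p'\otimes p'\rangle=\operatorname{diag}(\tfrac18,\tfrac38,0),\qquad\langle\cos^2\psi\;n_3\otimes n_3\rangle=\operatorname{diag}(\tfrac14,\tfrac1{12},\tfrac16).$$

Twice the first matrix minus three times the second is $\eta\otimes\eta-\frac12I$. This proves the second identity.

For fixed $n_3$, the mean of $\Theta_R$ is $-4\Sigma(n_3,n_3)$. The last two identities then follow from $\langle|n_3\cdot\tau|\,n_3\otimes n_3\rangle=\frac18(I+\tau\otimes\tau)$. ∎

**Proposition 2.5.** *Assume (H1)–(H2), and suppose that the spatial divergence $\operatorname{div}j_\varepsilon/L$ is bounded in $L^2(\mathcal U)$. Write $\omega=\rho\tau$ with $\rho=|\omega|$. Then, with $C$ universal,*

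$$\big|M'-\tfrac12\rho\,(I-\tau\otimes\tau)\big|\le C\,(\operatorname{tr}M'-\rho).\tag{2.8}$$

*Proof.* Fix $\chi$ as in Lemma 2.1. Let $f$ be the spatial part of $\chi k$, and let $\xi'$ denote the spatial frequency. Define $w$ by projecting $\hat f$ onto $(\xi')^\perp$ for $|\xi'|>L/2$, and by $\hat w=0$ elsewhere. Since $\operatorname{div}f$ is bounded in $L^2$, the field $w$ differs from the part of $f$ with $|\xi'|>L/2$ by $O(1/L)$ in $L^2$.

Put $\bar M=\int\chi^2dM'$ and $\bar\omega=\int\chi^2d\omega$. Let $\Sigma$ be traceless and symmetric with operator norm at most $1$. Then $4I+\Sigma\ge0$ and $8+\Theta_R\ge0$. We use (2.1), Plancherel's theorem, and Lemma 2.4 for the real and imaginary parts of $\hat w$:

$$(4I+\Sigma):\bar M\ge\limsup\int(4I+\Sigma)(w,w)=\limsup\Big\langle(8+\Theta_R)\int Q_R(\xi',\hat w)\,d\xi\Big\rangle .$$

Now apply Lemma 2.1 with $g=0$, $a=n_1/\sqrt3$ and $b=\sqrt3\,n_2$. Here $a\times b=n_3$. On $\{|\xi|_{ab}>L\}$ we have $|\xi'|>L/2$, so $\xi'\times\hat w=\xi'\times\hat f$. Hence

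$$\liminf\int Q_R(\xi',\hat w)\,d\xi\ge|n_3\cdot\bar\omega|\qquad\text{for every }R.$$

Fatou's lemma and Lemma 2.4 give

$$(4I+\Sigma):\bar M\ge4|\bar\omega|-\frac{\Sigma(\bar\omega,\bar\omega)}{2|\bar\omega|},$$

where the right side is zero if $\bar\omega=0$. Let $\chi^2$ increase to the indicator of a ball, and differentiate the measures. Using both $\Sigma$ and $-\Sigma$, we obtain

$$\big|\Sigma:(M'+\tfrac12\rho\,\tau\otimes\tau)\big|\le4(\operatorname{tr}M'-\rho).$$

This bounds the traceless part of the matrix in (2.8). Its trace is $\operatorname{tr}M'-\rho$. ∎

## 3. The case of a priori upper bounds on $G_\varepsilon$

In this section we pass to the limit in (1.3), assuming only $G_\varepsilon(0)\le C_0L^2$. Write $Q_t=\mathbb T^3\times(0,t)$. The commutation rules $[D_t,D_k]=i(E_\varepsilon)_k$ and $[D_l,D_k]=-i(\partial_lA_k-\partial_kA_l)$ give the standard identities

$$G_\varepsilon(t)+\int_{Q_t}|D_tu|^2+\sigma|E_\varepsilon|^2=G_\varepsilon(0),\tag{3.1}$$

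$$(iu,D_tu)=\operatorname{div}j_\varepsilon,\qquad\operatorname{div}\mathcal T_\varepsilon=(D_tu,\nabla_Au)+j_\varepsilon\times h_\varepsilon.\tag{3.2}$$

*Proof of Theorem 3.*

*Step 1: the limiting equations.* By (3.1), (H1) holds on $Q_T$. We extract so that (H2) holds, with $\mathsf v=(q_*,v_*)$, and so that $E_\varepsilon/L\rightharpoonup E_*$. By (3.2), $q_*=\operatorname{div}v_*$ and Proposition 2.5 applies.

By (1.3), $h_\varepsilon/L$ is bounded in $L^2_tH^1_x$. Its time derivative $-\operatorname{curl}E_\varepsilon/L$ is bounded in $L^2_tH^{-1}_x$. So $h_\varepsilon/L\to h_*$ strongly in $L^2(Q_T)$, and weakly in $L^2$ at each time.

Let $P\ge0$ be a weak-$*$ limit of $(1-|u|^2)^2/(4\varepsilon^2L^2)$, and set

$$\mathfrak e=\tfrac12(\operatorname{tr}M'-\rho_*)+P.$$

Propositions 2.2 and 2.5 give (1.11) and (1.12), as well as

$$\big|M'-\tfrac12\rho_*(I-\tau\otimes\tau)\big|\le C\mathfrak e.\tag{3.3}$$

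Define vector measures by $W_*\cdot b=\mathcal J(\mathbf e_0,b)$ and $\Pi\cdot b=M(\mathbf e_0,b)$ for spatial $b$. The definition of $\mathcal J$ and the limit of (1.3) give

$$\partial_tv_*=\nabla q_*+E_*+W_*,\qquad\partial_th_*=-\operatorname{curl}E_*,\qquad\sigma E_*=\operatorname{curl}(h_*-H)-v_*.\tag{3.4}$$

With $\mathcal T^d=-\frac12\rho_*\tau\otimes\tau+\mathcal R$, the limit of (3.2) is

$$\Pi=\operatorname{div}\big(S(v_*)+\mathcal T^d\big)-q_*v_*-v_*\times h_*.\tag{3.5}$$

By Helly's theorem we may assume that $L^{-2}G_\varepsilon(t)\to G_*(t)$ for every $t$. Then (3.1) yields

$$G_*(t)+\int_{Q_t}q_*^2+\sigma|E_*|^2+M(\mathbf e_0,\mathbf e_0)\le G_*(0).\tag{3.6}$$

Moreover $G_*(t)\,dt$ is the time marginal of $\frac12|v_*|^2+\frac12|h_*-H|^2+\frac12\rho_*+\mathfrak e$.

*Step 2: convergence at each time.* For a time interval $I$, the energy bound gives $\operatorname{tr}M'(\mathbb T^3\times I)\le C|I|$. Use (2.6) and $M\ge0$ with the vectors $s\mathbf e_0$ and $b/s$, and optimize in $s$. We get

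$$(|W_*|+|\Pi|)(\mathbb T^3\times I)\le C|I|^{1/2}.$$

So none of the measures in (3.4)–(3.5) charges a time slice, and $v_*$ has a weakly continuous representative.

Fix $t_0\in(0,T]$. Pass to any further subsequence along which $j_\varepsilon(0)/L$ and $j_\varepsilon(t_0)/L$ converge weakly. Let $\vartheta$ be smooth on $(-1,2)$, equal to $0$ on $(-1,0]$ and to $t_0$ on $[1,2)$, with $\vartheta'>0$ on $(0,1)$. The pullback of $(u,\mathsf A)$ by $(x,t)\mapsto(x,\vartheta(t))$ satisfies (H1), and its energy is $O(L^2)$ at each time.

The continuity argument above used only these two facts. So the limit of the pulled-back current is weakly continuous on $(-1,2)$. It equals $v_*\circ\vartheta$ on $(0,1)$, and it equals the two weak limits on the outer intervals. Those limits are therefore $v_*(0)$ and $v_*(t_0)$.

*Step 3: the case $\mathfrak e=0$.* Now $M'=\frac12\rho_*(I-\tau\otimes\tau)$. Since $M\ge0$, we can write $\Pi=-\frac12\rho_*V_*$ with $V_*\perp\tau$ and $\frac12\rho_*|V_*|^2\le M(\mathbf e_0,\mathbf e_0)$. Then (3.5) is (1.13).

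By (2.6), the quadratic form $M(a,a)+M(b,b)+\mathc J(a,b)$ in $(a,b)$ is nonnegative. It vanishes at $(\tau\times U,U)$ for each spatial $U$. Its derivative there in the direction $(\mathbf e_0,0)$ must vanish, so

$$2\Pi\cdot(\tau\times U)+W_*\cdot U=0.$$

This says $W_*=V_*\times\omega_*$, and (3.4) becomes (1.4). ∎

## 4. Square completion and convergence results

We now compare a limit from Section 3 with a calibrated solution $(v,h,V)$. Write

$$q=\operatorname{div}v,\qquad W=V\times\omega,\qquad U=2v+\operatorname{curl}X.$$

A tilde denotes a difference: $\tilde v=v_*-v$, and similarly for $\tilde h,\tilde q,\tilde E$. The modulated energy is

$$\begin{aligned}F(t)=G_*(t)&-\int v\cdot v_*+(h-H)\cdot(h_*-H)+\frac12\int|v|^2+|h-H|^2\\&-\frac12\int\operatorname{curl}X\cdot v_*+X\cdot h_*.\end{aligned}$$

The last integral is the pairing of $X$ with $\omega_*$. Hence $F\,dt$ is the time marginal of the nonnegative measure

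$$\tfrac12|\tilde v|^2+\tfrac12|\tilde h|^2+\mathfrak e+\tfrac12\rho_*(1-X\cdot\tau).\tag{4.1}$$

**Proposition 4.1.** *For every $t\in[0,T]$ we have $F(t)\le e^{Ct}F(0)$. The constant $C$ depends only on the calibrated solution and on $X$ and $K$.*

*Proof.*

*Step 1: the energy.* From (1.4) and (3.4), in the sense of measures in time,

$$\frac d{dt}\int v\cdot v_*+(h-H)\cdot(h_*-H)=\int-2qq_*-2\sigma E\cdot E_*+W\cdot v_*+v\cdot W_*,$$

$$\frac d{dt}\,\frac12\int|v|^2+|h-H|^2=\int-q^2-\sigma|E|^2+W\cdot v.$$

Also $\partial_t\omega_*=\operatorname{curl}W_*$. Combining these with (3.6), we obtain

$$F(t)-F(0)\le-\int_{Q_t}\tilde q^2+\sigma|\tilde E|^2+M(\mathbf e_0,\mathbf e_0)+W\cdot\tilde v+\tfrac12U\cdot W_*+\tfrac12\partial_tX\cdot\omega_*.\tag{4.2}$$

*Step 2: the stress.* For smooth fields, $\operatorname{div}S(v)-qv-v\times h=\omega\times v$. We expand the quadratic terms of (3.5) about $(v,h)$ and use the polarized form of this identity. This gives

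$$\Pi=\operatorname{div}\big(\mathcal T^d+S(\tilde v)\big)-\tilde q\tilde v-\tilde v\times\tilde h+\omega_*\times v+\omega\times\tilde v.$$

Test this equation with $V$ on $Q_t$:

$$-\int_{Q_t}W\cdot\tilde v=\int_{Q_t}-V\cdot\Pi-\nabla V:\mathcal T^d+\omega_*\cdot(v\times V)+R_1.$$

The remainder satisfies

$$R_1=-\nabla V:S(\tilde v)-V\cdot(\tilde q\tilde v+\tilde v\times\tilde h)\le\tilde q^2+C(|\tilde v|^2+|\tilde h|^2).$$

Introduce the space-time vector $Y=\mathbf e_0+V$. Then

$$M(\mathbf e_0,\mathbf e_0)+V\cdot\Pi=M(Y,Y)-M(Y,V),\qquad U\cdot W_*=\mathcal J(Y,U)-\omega_*\cdot(V\times U).$$

Since $\frac12V\times U+v\times V=\frac12V\times\operatorname{curl}X$, inequality (4.2) becomes

$$F(t)-F(0)\le\int_{Q_t}C(|\tilde v|^2+|\tilde h|^2)+\mathcal Q_1+\mathcal Q_2,\tag{4.3}$$

where

$$\mathcal Q_1=-M(Y,Y)+M(Y,V)-\tfrac12\mathcal J(Y,U),$$

$$\mathcal Q_2=\tfrac12\omega_*\cdot(V\times\operatorname{curl}X-\partial_tX)-\nabla V:\mathcal T^d.$$

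*Step 3: completing the square.* Apply (2.6) with $a=Y-V/2$ and $b=U/2$. This gives

$$\mathcal Q_1\le\tfrac14\big(M'(V,V)+M'(U,U)-\omega_*\cdot(V\times U)\big).$$

Let $V_\perp$ be the projection of $V$ on $\tau^\perp$. By (3.3), the right side is at most

$$\tfrac18\rho_*|V_\perp-U\times\tau|^2+C\mathfrak e.$$

Since $|V_\perp-U\times\tau|\le|V-U\times\tau|$, condition (1.7) yields $\mathcal Q_1\le\frac K8\rho_*(1-X\cdot\tau)+C\mathfrak e$.

By (1.12) and (1.8),

$$\mathcal Q_2\le\tfrac12\rho_*\,\tau\cdot\big((\tau\cdot\nabla)V+V\times\operatorname{curl}X-\partial_tX\big)+C\mathfrak e\le\tfrac K2\rho_*(1-X\cdot\tau)+C\mathfrak e.$$

In view of (4.1) and (4.3), $F(t)\le F(0)+C\int_0^tF$. Gronwall's lemma concludes the proof. ∎

*Proof of Theorem 1.* Take any subsequence as in Section 3. Since $X\cdot\omega=|\omega|$, assumption (1.9) gives

$$F(0)=G_*(0)-\mathcal G(v(0),h(0))\le0.$$

So $F(t)\le0$ for every $t$. By (4.1) and weak continuity, $v_*=v$ and $h_*=h$ at every time. The inequality $F(t)\le0$ now reads $G_*(t)\le\mathcal G(v(t),h(t))$.

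Proposition 2.3 at time $t$ shows that equality holds, and that the three squared norms in (2.7) tend to zero. Finally,

$$\frac{\nabla_Au}L-iuv=\frac{\nabla_Au-iuj_\varepsilon}L+iu\Big(\frac{j_\varepsilon}L-v\Big),$$

which gives (1.10). The limit does not depend on the subsequence, so the whole family converges. ∎

## 5. Calibrated solutions and well-prepared data

This section proves Theorem 2.

### 5.1 Unit calibrations

For a vector field $X$ put $\kappa=(X\cdot\nabla)X$, and consider

$$V=\kappa+2v\times X,\qquad\partial_tX+(V\cdot\nabla)X=(X\cdot\nabla)V+(V\cdot\kappa)X.\tag{5.1}$$

**Lemma 5.1.** *If $|X|=1$ and (5.1) holds, then (1.7) and (1.8) hold.*

*Proof.* We have $|\tau-X|^2=2(1-X\cdot\tau)$ and $V=(2v+\operatorname{curl}X)\times X$. This gives (1.7).

Write $B(a,b)=b\cdot(a\cdot\nabla)V$. Differentiating $X\cdot V=0$ gives $B(X,X)=-V\cdot\kappa$ and

$$\tau\cdot(V\times\operatorname{curl}X)=-B(\tau,X)-\tau\cdot(V\cdot\nabla)X.$$

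By (5.1), the left side of (1.8) therefore equals $B(\tau-X,\tau-X)+(V\cdot\kappa)(1-X\cdot\tau)$. ∎

Every smooth solution of (1.4) satisfies

$$\partial_t\omega+(V\cdot\nabla)\omega=(\omega\cdot\nabla)V-\omega\operatorname{div}V.\tag{5.2}$$

If $\omega$ vanishes nowhere and (1.5) holds, it follows that $X=\omega/|\omega|$ solves (5.1). This proves item 1.

For item 2 we solve (1.4) and (5.1) for $(v,h,X)$, at first without constraints. With $w=2v\times X$, the system is

$$\begin{aligned}\partial_tv&=\nabla\operatorname{div}v+E+V_l\nabla v_l-(V\cdot\nabla)v+V\times h,\\ \sigma\partial_th&=\Delta h+\operatorname{curl}(v+\operatorname{curl}H),\\ \partial_tX&=X_iX_j\partial_{ij}X+(X\cdot\nabla)w-(w\cdot\nabla)X+(V\cdot\kappa)X.\end{aligned}$$

For an integer $s\ge4$ define

$$\mathcal N^2=1+\|(v,h,X)\|_{H^s}^2,\qquad\mathcal D^2=\|\operatorname{div}v\|_{H^s}^2+\|\nabla h\|_{H^s}^2+\sum_{|\alpha|\le s}\|(X\cdot\nabla)\partial^\alpha X\|_{L^2}^2.$$

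Let $\Lambda$ denote bounds depending only on $s$, $\sigma$, $H$ and the $H^4$ norm of $(v,h,X)$. That norm controls the $W^{2,\infty}$ norm. The usual product and commutator inequalities give

$$\|w\|_{H^s}\le\Lambda\mathcal N,\qquad\|\kappa\|_{H^s}+\|V\|_{H^s}+\|E\|_{H^s}\le\Lambda(\mathcal D+\mathcal N).$$

Apply $\partial^\alpha$ to each equation and test with $\partial^\alpha$ of its unknown. The leading terms give $-c\mathcal D^2+\Lambda\mathcal N^2$. All other terms are at most $\Lambda\mathcal N(\mathcal D+\mathcal N)$. Apart from the usual transport terms, three of them need comment.

- In $\int\partial^\alpha v\cdot V_l\nabla\partial^\alpha v_l$, an integration by parts produces $\operatorname{div}\partial^\alpha v$.
- In $\int\partial^\alpha X\cdot(X\cdot\nabla)\partial^\alpha w$, an integration by parts produces $(X\cdot\nabla)\partial^\alpha X$.
- In $[\partial^\alpha,X_iX_j]\partial_{ij}X$, the terms with one derivative on the coefficient are multiples of $\partial_lX_i\,(X\cdot\nabla)\partial_i\partial^{\alpha-\mathbf e_l}X$. Their $L^2$ norm is at most $\Lambda\mathcal D$. The remaining terms have norm at most $\Lambda\mathcal N$.

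Thus $\frac d{dt}\mathcal N^2\le\Lambda\mathcal N^2$. The same estimate holds for Fourier-Galerkin approximations. By compactness we obtain a smooth solution, on an interval determined by the $H^4$ norm of the data.

It remains to recover the constraints. The function $\operatorname{div}h$ solves a heat equation with zero data, so it vanishes. The function $\psi=|X|^2-1$ solves

$$\partial_t\psi+V\cdot\nabla\psi=(X\cdot\nabla)^2\psi+2(V\cdot\kappa)\psi$$

with zero data, so it vanishes too. Finally let $\rho\ge0$ solve

$$\partial_t\rho+V\cdot\nabla\rho=-\rho(\operatorname{div}V+V\cdot\kappa),\qquad\rho(0)=\rho_0.$$

Then $\rho X$ and $\omega$ solve the linear equation (5.2) with the same data, so $\omega=\rho X$. Lemma 5.1 completes the proof of item 2.

### 5.2 Planar calibrations with two signs

Fix a smooth function $\zeta(x_1,x_2)$, and solve (1.4) for planar data with

$$V=2\zeta\,v\times\mathbf e_3.\tag{5.3}$$

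The preceding estimate, with $X$ absent, gives a local smooth solution. It also gives

$$\frac d{dt}\mathcal N^2\le C_\zeta\big(1+\|v\|_{L^\infty}^2+\|h\|_{L^\infty}+\|\nabla v\|_{L^\infty}\big)\mathcal N^2.\tag{5.4}$$

The scalar vorticity satisfies $\partial_t\omega+\operatorname{div}(\omega V)=0$.

**Lemma 5.2.** *Let $\theta_0(x_1,x_2)$ be smooth, with $|\theta_0|\le1$ and $\theta_0\omega_0=|\omega_0|$. Let $\theta$ be its transport by $V$. The solution is calibrated by $X=\theta\mathbf e_3$ as long as $\zeta=\operatorname{sign}\theta$ on $\{\theta\ne0\}$.*

*Proof.* The identity $\theta\omega=|\omega|$ is preserved by the flow. Since $\theta$ is smooth and $|\theta|\le1$,

$$|\operatorname{curl}X|^2=|\nabla\theta|^2\le C(1-|\theta|)\le C(1-X\cdot\tau).$$

Where $\theta\ne0$, we also have $|\zeta\mathbf e_3-\tau|^2=2(1-\zeta\tau_3)\le4(1-X\cdot\tau)$. Where $\theta=0$, we have $1-X\cdot\tau=1$. This proves (1.7).

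For (1.8), note that

$$V\times\operatorname{curl}X-\partial_tX=-(\partial_t\theta+V\cdot\nabla\theta)\mathbf e_3=0,$$

and that $\tau\cdot(\tau\cdot\nabla)V\le C(1-\tau_3^2)\le2C(1-X\cdot\tau)$. ∎

For item 3, choose $\theta_0$ whose positive and negative parts have disjoint supports. Then choose $\zeta=\pm1$ on neighborhoods of these supports. Lemma 5.2 applies for a short time.

### 5.3 Well-prepared data

Upper bound constructions in bounded domains are given in [BJOS]. We give a direct construction on the torus, by averaging over projections in the spirit of [HKL].

Choose bounded constant vectors $c_\varepsilon$ with $\int(Lh_0+c_\varepsilon)\in2\pi\mathbb Z^3$. Choose a line bundle and a connection $A$ with curvature $Lh_0+c_\varepsilon$. Set $\alpha=A+Lv_0$, so that $\operatorname{curl}\alpha=L\omega_0+O(1)$.

*Step 1: a vector-valued section.* Take cutoffs $\chi_p$ supported in balls $B(p,L^{-1/3})$, with $\sum\chi_p^2=1$ and $\sum|\nabla\chi_p|^2\le CL^{2/3}$. On each ball, choose coordinates centered at $p$ with third axis along $\omega_0(p)$. In a suitable gauge,

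$$\alpha=\lambda x_1\mathbf e_2+O(L^{1/3}),\qquad\lambda=L|\omega_0(p)|+1.$$

Define a unit vector $\Psi_p(x)\in L^2(\mathbb R,d\eta)$ by

$$\Psi_p(x)(\eta)=(\pi\lambda)^{-1/4}e^{i\eta x_2}e^{-(\eta-\lambda x_1)^2/(2\lambda)}.$$

Then $|(\nabla-i\lambda x_1\mathbf e_2)\Psi_p|^2=\lambda$. Project on a large finite-dimensional subspace and renormalize. This changes $\Psi_p$ arbitrarily little in $C^1$.

The family $\Psi=(\chi_p\Psi_p)_p$ is then a finite collection of smooth sections $\Psi_k$, and

$$|\Psi|=1,\qquad|\nabla_\alpha\Psi|^2=\sum_p\chi_p^2|\nabla_\alpha\Psi_p|^2+|\nabla\chi_p|^2\le L|\omega_0|+CL^{5/6}.$$

*Step 2: a random projection.* Let $z_k$ be independent standard complex Gaussians, and set

$$w=\sum z_k\Psi_k,\qquad u=\frac w{\sqrt{|w|^2+\varepsilon^2}}.$$

At a given point, write $\nabla_\alpha\Psi=i\beta\Psi+\Psi'$, with $\beta$ real and $\Psi'\perp\Psi$. Then $\nabla_\alpha w=i\beta w+\xi$. The vector $\xi$ is a circular Gaussian independent of $w$, with $\mathbb E|\xi|^2=|\Psi'|^2$. The variable $|w|^2$ is exponential with mean one. Therefore

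$$\mathbb E|\nabla_\alpha u|^2\le|\beta|^2+\frac{|\Psi'|^2}2\int_0^\infty\Big(\frac1{s+\varepsilon^2}+\frac{\varepsilon^4}{(s+\varepsilon^2)^3}\Big)e^{-s}ds\le(L+C)|\nabla_\alpha\Psi|^2.$$

Similarly,

$$\mathbb E\,\varepsilon^{-2}(1-|u|^2)^2\le1,\qquad\mathbb E|\nabla_\alpha u|\le|\beta|+|\Psi'|\,\mathbb E|w|^{-1}\le C\sqrt L.$$

So some realization satisfies

$$\frac1{L^2}\int\Big(\frac12|\nabla_\alpha u|^2+\frac{(1-|u|^2)^2}{4\varepsilon^2}\Big)+L^{-3/4}\|\nabla_\alpha u\|_{L^1}\le\frac12\int|\omega_0|+o(1).$$

In particular $\|\nabla_\alpha u\|_{L^1}=o(L)$. Since $\nabla_Au=\nabla_\alpha u+iLv_0u$, expanding the square gives the energy bound in (1.9). Also $j_\varepsilon/L\to v_0$ in $L^1$, hence weakly in $L^2$.

For planar data, take $c_\varepsilon$ vertical and carry out the construction on $\mathbb T^2$. This completes the proof of Theorem 2. ∎

## 6. Vortices of both signs

We prove Theorem 4 by placing vortices and antivortices in alternating thin lanes, so that the two populations pass each other. All fields in this section are planar, $H=0$, and $\nabla^\perp=(-\partial_2,\partial_1)$.

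### 6.1 Solutions with $m$ pairs of lanes

Let $\rho_0^+(x_1)\ge0$ be smooth, periodic, and positive exactly on $(-\frac14,0)$. Let $\rho_0^-(x_1)=\rho_0^+(-x_1)$ and $\omega_0=\rho_0^+-\rho_0^-$.

Let $y=mx_2$, taken modulo $1$. Choose three smooth, even, periodic functions of $y$:

- $\beta\ge0$ has mean $1$ and is supported in $|y|\le\frac1{10}$.
- $\theta_0$ takes values in $[-1,1]$. It equals $1$ on $|y|\le\frac1{10}$ and $-1$ on $|y-\frac12|\le\frac1{10}$. Its positive part is supported in $|y|\le\frac18$, and its negative part in $|y-\frac12|\le\frac18$.
- $\zeta$ equals $1$ on $|y|\le\frac15$ and $-1$ on $|y-\frac12|\le\frac15$.

Solve (1.4) and (5.3) with the data

$$\omega_0^m=\rho_0^+(x_1)\beta(y)-\rho_0^-(x_1)\beta(y-\tfrac12),\qquad h_0^m=0,\qquad v_0^m=\mathbf e_2+\nabla^\perp\Delta^{-1}\omega_0^m.$$

The solution $(v^m,h^m)$ inherits the symmetries of the data. It is $1/m$-periodic in $x_2$, the component $v_1^m$ is odd in $x_2$, and $v_2^m$ and $h^m$ are even.

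**Lemma 6.1.** *There is $T>0$, independent of $m$, such that $(v^m,h^m)$ is a calibrated solution on $[0,T]$. On this interval $\omega^m$ and $h^m$ are bounded in $L^\infty$, and $v^m$ is bounded in $L^\infty_tW^{1,4}_x$, uniformly in $m$.*

*Proof.* We drop the index $m$. Consider times $t\le1$ up to which the solution is smooth and the flow of $V$ has moved $y$ by at most $\frac1{20}$. For such times Lemma 5.2 applies, and $\zeta=\operatorname{sign}\omega$ near each point where $\omega\ne0$. Along trajectories,

$$\frac d{dt}|\omega|=-2|\omega|\,(|\omega|-\zeta h),\qquad\text{while}\qquad\sigma\partial_th=\Delta h-h+\omega.$$

The maximum principle gives $|\omega|,|h|\le\|\omega_0^m\|_{L^\infty}\le C$.

Write $v=\bar v+\nabla^\perp\Delta^{-1}(\omega-h)+\nabla\phi$, where $\bar v$ is the mean of $v$. Let $\mathbb Q$ be the projection on gradients. Then

$$\partial_t\bar v=-\frac{\bar v}\sigma-2\int|\omega|v,\qquad\partial_t\nabla\phi=\Big(\Delta-\frac1\sigma\Big)\nabla\phi-2\mathbb Q(|\omega|v),\qquad\nabla\phi(0)=0.$$

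The projection $\mathbb Q$ is bounded on $L^4$, so Duhamel's formula gives

$$\|\nabla\phi(t)\|_{C^1}\le C\int_0^t(t-s)^{-3/4}\|v(s)\|_{L^\infty}\,ds.$$

By the singular Gronwall inequality, $\|v\|_{L^\infty}+\|\nabla\phi\|_{C^1}\le C$. Hence also $\|v\|_{W^{1,4}}\le C$. These constants do not depend on $m$.

Both $\operatorname{curl}v$ and $\operatorname{div}v$ are now bounded. The logarithmic inequality of [BKM] gives $\|\nabla v\|_{L^\infty}\le C\log(e+\mathcal N)$, and (5.4) excludes a loss of smoothness.

It remains to bound the transverse velocity $V_2=-2\zeta v_1$. By symmetry, $\bar v_1=0$ and $\partial_1\phi$ vanishes on the lines $x_2\in\frac1m\mathbb Z$. So $|\partial_1\phi|\le C/m$. For functions $f$ that are $1/m$-periodic in $x_2$, the heat kernel satisfies

$$\|\partial_2e^{s\Delta}f\|_{L^\infty}\le Cs^{-1/2}e^{-m^2s}\|f\|_{L^\infty}.$$

Integrating in $s$ gives $|\partial_2\Delta^{-1}(\omega-h)|\le C/m$. Thus $|V_2|\le C/m$, and $y$ moves by at most $Ct$. A continuity argument proves the lemma with $T=\min(1,1/(40C))$. ∎

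### 6.2 The limit

*Proof of Theorem 4.* By Lemma 6.1 and (1.4), $\partial_tv^m$ is bounded in $L^\infty_tH^{-1}_x$. So, along a subsequence, $v^m\to v$ uniformly. We may also assume that $h^m\to h$ and $(\omega^m)^\pm\to\rho^\pm$ weakly-$*$ in $L^\infty$.

The limits do not depend on $x_2$, and $v_1=0$. Moreover $\partial_1v_2=\rho^+-\rho^--h$ is bounded. Each of $(\omega^m)^\pm$ solves its own continuity equation, with velocity $\pm2v^m\times\mathbf e_3$. Passing to the limit,

$$\partial_t\rho^\pm\pm2\partial_1(v_2\rho^\pm)=0,\qquad\rho^\pm(0)=\rho_0^\pm.$$

Since $v_2$ is Lipschitz in $x_1$, the densities $\rho^\pm$ are the push-forwards of $\rho_0^\pm$ by bi-Lipschitz flows.

The initial velocity is $v_0=\mathbf e_2+\nabla^\perp\Delta^{-1}\omega_0$. Its second component has mean $1$ and is maximal at $x_1=0$, so it is positive there. For small $t>0$, the right endpoint $x^+(t)$ of the support of $\rho^+$ is therefore positive. Likewise the left endpoint $x^-(t)$ of the support of $\rho^-$ is negative.

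The function $v_2\min(\rho^+,\rho^-)$ is then positive almost everywhere on $(x^-(t),x^+(t))$, and zero elsewhere. Consequently, for all small $t>0$,

$$\partial_t\omega+2\partial_1(|\omega|v_2)=-4\partial_1\big(v_2\min(\rho^+,\rho^-)\big)\ne0.$$

So (1.6) fails on every interval $(0,t)$.

We finally realize this limit by solutions of (1.3). We have $v_0^m\to v_0$ uniformly and $\int|\omega_0^m|=\int|\omega_0|$. Hence $\mathcal G(v_0^m,0)\to\mathcal G(v_0,0)$.

For each $m$, Theorem 2 provides planar data that are well prepared for $(v_0^m,0)$. By Theorem 1, the normalized currents and fields of the corresponding solutions converge to $(v^m,h^m)$ as $\varepsilon\to0$. For small $\varepsilon$ their normalized energies are bounded independently of $m$. The weak topology is metrizable on bounded subsets of $L^2$. So a sufficiently small choice of $\varepsilon=\varepsilon_m$ gives a sequence that is well prepared for $(v_0,0)$ and converges weakly to $(v,h)$. ∎
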